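# Bohr–Sommerfeld conditions and a Weyl law for the quasinormal modes of subextremal Kerr black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all large quasinormal frequencies of a Kerr black hole in a fixed sector around the real axis. The result covers every subextremal rotation and every integer spin, including gravitational perturbations. The modes are simple, are labelled by three quantum numbers, and satisfy two Bohr–Sommerfeld conditions with exponentially small remainders. We deduce that the number of frequencies of modulus at most $R$ in the sector is a constant times $R^3$, up to $O(R^2)$. The proof turns the photon region into an elliptic critical point by a complex rotation, and computes analytic symbols along closed complex contours.

## 1 Introduction

A perturbed black hole rings at complex frequencies, called quasinormal frequencies. At high frequency they should be governed by the trapped light rays, just as the energy levels of a quantum system are governed by its classical orbits. The problem is not self-adjoint, however. Its resolvent can be exponentially large away from the spectrum, so approximate solutions neither prove that a frequency exists nor show that none has been missed.

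We consider the Kerr black hole of mass $M$ and rotation parameter $a$, with $|a|<M$, and a field of spin $s\in\mathbb Z$. For $p=(\omega,m,A)$, put
$$\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-),\qquad r_-<r_+,$$
$$b=a\omega,\qquad K=(r^2+a^2)\omega-am,\qquad \lambda=A+b^2-2bm,$$
$$V=K^2-\lambda\Delta,\qquad W=(x^2-1)(A+b^2x^2)+m^2 .$$
Teukolsky's equation [Teu] separates into two equations of the form
$$(\varpi\,\partial_z)^2u=Qu,\qquad Q=Q_0+Q_1+Q_2, \tag{1.1}$$
with the following coefficients.

| | $z$ | $\varpi$ | $Q_0$ | $Q_1$ | $Q_2$ |
|---|---|---|---|---|---|
| radial | $r$ | $\Delta$ | $-V$ | $-is(2K'\Delta-K\Delta')$ | $s^2(M^2-a^2)$ |
| angular | $x$ | $x^2-1$ | $W$ | $2sx(m-b(x^2-1))$ | $s^2$ |

Our radial unknown is $\Delta^{s/2}$ times Teukolsky's, and $A$ is his separation constant plus $s(s+1)$.

**Definition 1.1.** Let $|\arg\omega|<\pi/4$, $m\in\mathbb Z$ and $A\in\mathbb C$. The triple $p$ is a *quasinormal mode* if both conditions below hold.

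- $A$ is an *angular eigenvalue*: the angular equation has a non-zero solution $(1-x)^{|m+s|/2}(1+x)^{|m-s|/2}g(x)$ with $g$ holomorphic near $[-1,1]$.
- The radial equation has a non-zero solution which is both ingoing and outgoing. *Ingoing* means equal to $(r-r_+)^{-s/2-iK(r_+)/(r_+-r_-)}$ times a function holomorphic at $r_+$. *Outgoing* means exponentially decaying as $r\to\infty$ in the direction $e^{i\pi/4}$.

The mode is *simple* if $A$ is algebraically simple and, along the corresponding branch of eigenvalues, $\omega$ is a simple zero of the Wronskian of the ingoing and outgoing solutions.

These are the usual separated modes [Teu, Lea], with the condition at infinity expressed by complex scaling as in [Stu1].

**Theorem 1.2.** *Let $|a|<M$ and $s\in\mathbb Z$. There are $\nu_0,\theta_0,\ell_0,C,c>0$ and a function $\Omega$, independent of $s$ and holomorphic near $[-1,1]\times[0,\nu_0]$, with*
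$$\Omega(\mu,\nu)=\Omega_0(\mu)-i\nu\,\Gamma(\mu)+O(\nu^2),\qquad \Omega_0>0,\quad\Gamma>0,$$
*such that the following holds.*

1. *To all integers $\ell\ge\ell_0$, $|m|\le\ell$ and $0\le n\le\nu_0\ell$ correspond distinct simple quasinormal modes $p_{\ell mn}$. With $h=(\ell+\frac12)^{-1}$, their frequencies are*
$$\omega_{\ell mn}=h^{-1}\,\Omega\big(hm,\,h(n+\tfrac12)\big)+O(h). \tag{1.2}$$
*More precisely, for the analytic symbols $\mathcal L,\mathcal I$ defined in (3.2),*
$$\mathcal L(p_{\ell mn})=\ell+\tfrac12+O(e^{-c/h}),\qquad \mathcal I(p_{\ell mn})=n+\tfrac12+O(e^{-c/h}). \tag{1.3}$$

2. *Every quasinormal mode with $|\omega|\ge C$ and $|\arg\omega|\le\theta_0$ is one of the $p_{\ell mn}$.*

3. *For $0<\theta\le\theta_0$, the number of modes with $C\le|\omega|\le R$ and $|\arg\omega|\le\theta$ is $w(\theta)R^3+O(R^2)$, where*
$$w(\theta)=\frac13\iint_{\substack{|\mu|\le1,\ 0\le\nu\le\nu_0\\ \arg\Omega\ge-\theta}}\frac{d\mu\,d\nu}{|\Omega(\mu,\nu)|^{3}}=\frac{\theta}{3}\int_{-1}^1\frac{d\mu}{\Omega_0^2\,\Gamma}+O(\theta^2).$$

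The angle $\theta_0$ depends on $a/M$ and is not explicit. We make no claim deeper in the lower half-plane, nor for $|a|=M$.

For spherically symmetric black holes, Sá Barreto and Zworski [SZ] described the frequencies in strips. Hitrik and Zworski [HZ] extended this to sectors, with exponential accuracy. They obtained a cubic lower bound, matching Jézéquel's upper bound [Jez] for Schwarzschild–de Sitter. Stucker [Stu2] recently proved a Weyl law for Schwarzschild. For $a=0$ we find $w(\theta)\sim2\cdot3^{7/2}M^3\theta$, in agreement with [HZ].

Less is known with rotation. Dyatlov obtained quantisation conditions in strips for slowly rotating Kerr–de Sitter black holes [Dya1]. He also counted the first band of frequencies under a pinching condition on the expansion rates [Dya2]. For Kerr itself, scalar quasinormal modes were constructed by Stucker [Stu1], who also proved a high-frequency gap, and by Gajic and Warnick [GW]. The approximation $\omega\approx(\ell+\frac12)\Omega_0-i(n+\frac12)\Gamma$ was derived formally by Yang et al. [Y], see also [Dol]. To our knowledge it had not been proved for the full subextremal range, even in a strip. Theorem 1.2 proves it, allows $n$ to be proportional to $\ell$, and shows that there are no other modes.

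The guiding idea comes from Reguer's study of non self-adjoint Toeplitz operators [Reg], and also appears in [HZ]. Near an elliptic critical point, a complex change of variables reduces the problem to the harmonic oscillator. With analytic data, the spectrum in a *fixed* neighbourhood is then given by action integrals over complex cycles. We cannot apply these theorems as they stand: we have two coupled complex spectral parameters, and the angular equation has to be controlled far from the bottom of its well. We therefore carry out the reduction directly on closed contours which enclose the turning points. The estimates then stay uniform when turning points merge with each other or with the poles. Quantisation by a closed contour goes back to Dunham [Dun], and ratios of Wronskians are a standard tool of the complex WKB method [Vor]. Our argument at the superradiant threshold is inspired by the monodromy method of Motl and Neitzke [MN].

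Section 2 studies the classical symbols and their actions. Section 3 contains the analytic semiclassical tools. In Section 4 we obtain the two quantisation conditions near the trapped parameters. In Section 5 we exclude all other parameters and prove Theorem 1.2. The contours are constructed in Appendix A.

### Notations

For $\kappa>0$ we write $\kappa\cdot p=(\kappa\omega,\kappa m,\kappa^2A)$. Homogeneity refers to this action, so that $Q_k$ has degree $2-k$. We put $|p|^2=|\omega|^2+|A|$.

A statement holds *for $p$ near $p_0$* if it holds for $p=h^{-1}\cdot\hat p$, uniformly for $h>0$ small and $\hat p$ in a small complex neighbourhood of $p_0$. The positive constants $c,C$ may change from line to line.

For a solution $u$ of (1.1) we write $Y=\varpi u'/u$, so that
$$\varpi Y'+Y^2=Q. \tag{1.4}$$

## 2 Classical symbols

### 2.1 The radial symbol

Let $\mathcal P$ be the set of real $p\ne0$ with $\omega\ge0$ for which some $\sigma\in[0,1]$ satisfies
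$$A+b^2\sigma\ge0,\qquad (1-\sigma)(A+b^2\sigma)\ge m^2. \tag{2.1}$$
The set $\mathcal P\cap\{|p|=1\}$ is compact. We shall use the identities
$$(1-x^2)\lambda=\big(b(1-x^2)-m\big)^2-W, \tag{2.2}$$
$$V=\omega^2r^4+(b^2-A)r^2+2M\lambda r+a^2(m^2-A). \tag{2.3}$$
The next lemma is a form of the known structure of trapping in Kerr, see for instance [Dya2].

**Lemma 2.1.** *For $p\in\mathcal P$, exactly one of the following holds on $[r_+,\infty)$.*

- **(a)** *$V>0$, $\omega>0$ and $K(r_+)>0$.*
- **(b)** *$K(r_+)\neq0$ and $\{V<0\}=(r_1,r_2)$, with $r_+<r_1<r_2\le\infty$. The finite endpoints are simple zeros of $V$, and there are no other zeros. One has $r_2=\infty$ exactly when $\omega=0$.*
- **(c)** *As in (b), except that $K(r_+)=0$ and $r_1=r_+$.*
- **(t)** *$V$ has a double zero $r_0>r_+$ with $V''(r_0)>0$, and $V>0$ elsewhere. In this case $\omega,\lambda,K>0$, $A>b^2$ and $A\ge m^2$.*

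*Proof.* By (2.1) and (2.2), $\lambda\ge0$, and $\lambda=0$ forces $m=b(1-\sigma)$. In that case $\omega>0$ and $K=\omega(r^2+a^2\sigma)>0$, which is (a).

Now let $\lambda>0$. We have $V(r_+)=K(r_+)^2$, and $V'(r_+)<0$ if this value is zero. If $\omega=0$, then $V=a^2m^2-\lambda\Delta$, and we are in case (b) or (c).

If $\omega>0$, then $V'$ is strictly convex on $(0,\infty)$. So $V$ increases, decreases, then increases to $+\infty$, and the first two stages may be absent. A zero of $K$ in $[r_+,\infty)$ makes $V$ negative somewhere. This gives (a), (b) or (c), unless $V$ has a multiple zero $r_0>r_+$.

At such a zero, $K^2=\lambda\Delta$ and $2KK'=\lambda\Delta'$, so $\lambda=4\omega^2r_0^2\Delta/(r_0-M)^2$. By (2.3),
$$A-b^2=2\omega^2r_0^2+\frac{M\lambda}{r_0}>0,\qquad V''(r_0)=8\omega^2r_0^2\Big(1-\frac{M\Delta}{r_0(r_0-M)^2}\Big)>0,$$
because $\Delta<(r_0-M)^2$ and $M<r_0$. Thus $r_0$ ends the decreasing stage, and $V>0$ elsewhere on $[r_+,\infty)$. Finally, $A>b^2$ makes $(1-\sigma)(A+b^2\sigma)$ decreasing in $\sigma$, so $A\ge m^2$. ∎

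Let $\mathcal T\subset\mathcal P$ be the set of *trapped* parameters, those in case (t). It is closed in $\mathcal P$, since both (a) and the existence of a negative value of $V$ are open conditions.

At a trapped parameter, choose $\sqrt V$ holomorphic near $r_0$ and positive on its right. Define a local coordinate $t$, real and increasing on the real axis, by
$$\frac{t^2}{2}=\int_{r_0}^r\sqrt V\,\frac{dr}{\Delta},$$
and put $\zeta=e^{-i\pi/4}t$. Then
$$i\sqrt V\,\frac{dr}{\Delta}=-\zeta\,d\zeta. \tag{2.4}$$
In the rotated coordinate $\zeta$, the top of the barrier is the elliptic critical point of a harmonic oscillator.

### 2.2 Action integrals

Let $\mathcal O$ be the set of real $p$ with $A\ge m^2$ and $A>b^2$. It contains $\mathcal T$. On $\mathcal O$,
$$W=(x^2-x_+^2)(B+b^2x^2),\qquad 0\le x_+\le1,\qquad B=A-b^2+b^2x_+^2>0 .$$
We define two holomorphic functions of degree one, in complex neighbourhoods of $\mathcal O$ and $\mathcal T$ respectively:
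$$L(p)=\frac1{2\pi i}\oint\frac{\sqrt W}{x^2-1}\,dx,\qquad I(p)=\frac1{2\pi i}\oint\frac{i\sqrt V}{\Delta}\,dr .$$
The first cycle is a thin ellipse around $[-1,1]$, on which $\sqrt W$ is odd and is positive for real $x>1$ when $p\in\mathcal O$. The second is a small circle around $r_0$, with the branch of $\sqrt V$ chosen above.

Collapsing the ellipse gives, on $\mathcal O$,
$$L=|m|+\frac1\pi\int_{-x_+}^{x_+}\frac{\sqrt{-W}}{1-x^2}\,dx,\qquad \partial_AL=\frac1{2\pi}\int_0^\pi\frac{d\varphi}{\sqrt{B+b^2x_+^2\cos^2\varphi}}>0 .$$
Hence, for real $p$ close to $\mathcal O$, the inequality $A\ge m^2$ is equivalent to $L\ge|m|$. Also $\partial_\omega L=2a^2\omega\langle x^2\rangle\,\partial_AL$. Here $\langle\cdot\rangle$ is the average over $x=x_+\cos\varphi$, for the positive density in the last integral. When $L$ and $m$ are fixed, we therefore have
$$\frac{dA}{d\omega}=-2a^2\omega\langle x^2\rangle,\qquad \frac{d\lambda}{d\omega}=2a\big\langle b(1-x^2)-m\big\rangle. \tag{2.5}$$

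**Proposition 2.2.** *For each $\mu\in[-1,1]$ there is exactly one $p(\mu)\in\mathcal T$ with $L=1$ and $m=\mu$. Its frequency $\Omega_0(\mu)$ is real-analytic.*

*The equation $L(\omega,\mu,\mathcal A)=1$ defines a function $\mathcal A(\omega,\mu)$, holomorphic near $\{|\mu|\le1,\ 0\le\omega\le\Omega_0(\mu)\}$. On this set $(\omega,\mu,\mathcal A)\in\mathcal O$, and $\mathcal A(0,\mu)=1$.*

*The function $J(\omega,\mu)=I(\omega,\mu,\mathcal A(\omega,\mu))$ satisfies $J=0$ and $\partial_\omega J=i/\Gamma(\mu)$ at $\omega=\Omega_0(\mu)$, with $\Gamma>0$.*

*Proof.* Near a point of $\mathcal T$, let $V_c(p)$ be the critical value of $V$ close to $r_0$. Locally, $\mathcal T=\{V_c=0,\ L\ge|m|\}$. At $r_0$ we have $K=\sqrt{\lambda\Delta}$. So, with $L$ and $m$ fixed, (2.5) gives
$$\frac{dV_c}{d\omega}=2\Delta\Big(\sqrt\lambda\,\frac{r_0^2+a^2}{\sqrt\Delta}-a\big\langle b(1-x^2)-m\big\rangle\Big).$$
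This is positive, since $(r_0^2+a^2)/\sqrt\Delta>|a|$ and, by (2.2), $|b(1-x^2)-m|\le\sqrt\lambda$ on $[-x_+,x_+]$.

Thus $(L,m,V_c)$ are local analytic coordinates. The map $m:\mathcal T\cap\{L=1\}\to[-1,1]$ is then a local homeomorphism from a compact space, hence a covering. For $m=0$, trapping means
$$\lambda/\omega^2=\min_{r>r_+}(r^2+a^2)^2/\Delta,$$
and this equation implies $A>0$. The fibre over $0$ is therefore one point, and the covering is a bijection.

By (2.5), lowering $\omega$ to $0$ with $L$ and $m$ fixed increases $A$ by a bounded amount. So $p$ stays in a compact subset of $\mathcal O$. This defines $\mathcal A$, and $L=\sqrt A$ when $\omega=0$.

On $\mathcal T$, the integrand of $I$ is holomorphic inside the circle, so $I=0$. Differentiating under the integral and taking the residue gives $dI=i\,dV_c/(\Delta\sqrt{2V''})$, evaluated at $r_0$. Hence $\Gamma=\Delta\sqrt{2V''}\,(dV_c/d\omega)^{-1}>0$. ∎

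The function $\Omega$ of Theorem 1.2 is defined by
$$J(\Omega(\mu,\nu),\mu)=\nu,\qquad \Omega(\mu,0)=\Omega_0(\mu).$$

## 3 Analytic semiclassical tools

### 3.1 Analytic symbols

Let $q$ be a branch of $\sqrt{Q_0}$, away from the zeros of $Q_0$ and $\varpi$. The formal solution $\sum Y_k$ of (1.4), with $Y_k$ of degree $1-k$, is given by
$$Y_0=q,\qquad 2qY_k=Q_k-\varpi Y_{k-1}'-\sum_{j=1}^{k-1}Y_jY_{k-j}, \tag{3.1}$$
where $Q_k=0$ for $k\ge3$.

**Lemma 3.1.** *Locally uniformly in $z$ and for $p$ near $p_0$, one has $|Y_k|\le C^{k+1}k!\,h^{k-1}$. For $\delta_0>0$ small, the sum $Y_+=\sum_{k\le\delta_0/h}Y_k$ equals $q+O(1)$ and solves (1.4) up to $O(e^{-c/h})$.*

*Proof.* By homogeneity it is enough to estimate $Y_k$ at $\hat p$. On a small disc, let $d(z)\le1$ be the distance to the boundary, and use Nagumo's norms $\|f\|_k=\sup d^k|f|$. Cauchy's inequality gives $\|f'\|_k\le ek\|f\|_{k-1}$. So $y_k=\|Y_k\|_k$ satisfies
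$$y_k\le C\Big(1+ky_{k-1}+\sum_{j=1}^{k-1}y_jy_{k-j}\Big).$$
Since $\sum_{j=1}^{k-1}j!(k-j)!\le k!$, induction gives $y_k\le D^{2k-1}k!$ for $k\ge1$ and $D$ large.

If $N=\lfloor\delta_0/h\rfloor$, the error in (1.4) is $\varpi Y_N'+\sum Y_iY_j$, the sum being over $i,j\le N$ with $i+j>N$. It is bounded by $h^{-2}\sum_{N<k\le2N+1}(Ckh)^k$, which is exponentially small for $\delta_0$ small. ∎

We write $Y_-$ for the sum built from $-q$. Decreasing $\delta_0$ only changes $Y_\pm$ by exponentially small terms.

On the two cycles of Section 2.2, take $q=\sqrt W$ and $q=i\sqrt V$. Let $L_k$ and $I_k$ be the corresponding periods $\frac1{2\pi i}\oint Y_k\,dz/\varpi$, and put
$$\mathcal L=L+\sum_{2\le k\le\delta_0/h}L_k=L+O(h),\qquad \mathcal I=I+\sum_{2\le k\le\delta_0/h}I_k=I+O(h). \tag{3.2}$$

**Lemma 3.2.** *On either cycle, and for either sign of $q$, the period of $Y_1$ is $-\frac12$. Hence the period of $Y_+$ is $\mathcal L-\frac12$ or $\mathcal I-\frac12$.*

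*Proof.* We have $Y_1/\varpi=-Q_0'/(4Q_0)+Q_1/(2q\varpi)$. Each cycle encloses two zeros of $Q_0$, so the first term contributes $-\frac12$.

In the angular case the second term is even in $x$, and its integral over the ellipse vanishes. In the radial case it equals
$$\mp s\,\partial_r\log\big((K+\sqrt V)/\sqrt\Delta\big).$$
The logarithm is single-valued on a small circle, because $K(r_0)>0$ and $V(r_0)=0$ at a trapped parameter. ∎

### 3.2 Good contours

**Definition 3.3.** A piecewise $C^1$ path $\gamma:[0,1]\to\mathbb C$ avoiding the zeros of $Q_0$ and $\varpi$ is *good for $q$* if, at the parameter $p_0$, one has $\operatorname{Re}(q\gamma'/\varpi)>0$ on each closed piece. The branch $q$ is continued along $\gamma$.

For $p$ near $p_0$, a solution of (1.1) has *type $q$* at a point if $Y=Y_++O(e^{-c/h})$ there.

**Lemma 3.4.** *Let $\gamma$ be good for $q$ and let $p$ be near $p_0$. If $|Y+q|\ge c_0/h$ at $\gamma(0)$ for a fixed $c_0>0$, then $u$ has type $q$ on $\gamma([\tau_0,1])$ for every fixed $\tau_0>0$. If $u$ has type $q$ at $\gamma(0)$, it has type $q$ on all of $\gamma$.*

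*Proof.* Let $e_\pm=\varpi Y_\pm'+Y_\pm^2-Q$. Put $f=(Y-Y_+)/(Y-Y_-)$, with $f=1$ at zeros of $u$. From (1.4),
$$\varpi f'=-(Y_+-Y_-)f+\frac{(1-f)(e_-f-e_+)}{Y_+-Y_-}.$$
Since $Y_+-Y_-=2q+O(1)$ and $\gamma$ is good,
$$\frac{d|f|}{d\tau}\le-\frac ch|f|+Ce^{-c/h}(1+|f|)^2 .$$
The hypothesis bounds $|f(\gamma(0))|$ independently of $h$. So $f$ stays bounded, and
$$|f(\gamma(\tau))|\le e^{-c\tau/h}|f(\gamma(0))|+Ce^{-c/h}.$$
We conclude with $Y-Y_+=(Y_+-Y_-)f/(1-f)$. ∎

## 4 Local study

### 4.1 The angular condition

The angular eigenvalues are those of the operator
$$-\partial_x(1-x^2)\partial_x+\frac{(m+sx)^2}{1-x^2}+s^2-b^2x^2+2bsx \tag{4.1}$$
on $L^2(-1,1)$. For $b=0$ it is self-adjoint with compact resolvent. Its eigenvalues are then $\ell(\ell+1)$ with $\ell\ge\max(|m|,|s|)$, and they are simple. The terms containing $b$ form a bounded holomorphic perturbation.

**Proposition 4.1.** *If $p$ is near a point of $\mathcal O$ and $A$ is an angular eigenvalue, then $\mathcal L(p)\in\mathbb Z+\frac12+O(e^{-c/h})$.*

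*Proof.* Let $S$ be the eigenfunction. Its factor $g$ solves an equation whose only finite singular points are $\pm1$, so $g$ is entire. Hence $Y$ is meromorphic on $\mathbb C$.

Lemma A.1 provides a contour, good for $q=\sqrt W$, from a point $x_1>1$ to the imaginary axis. Fix $x_2\in(1,x_1)$. Integration by parts gives
$$(x_2^2-1)(S'\bar S)(x_2)=\int_1^{x_2}(x^2-1)|S'|^2+\Big(A-s^2+b^2x^2-2bsx+\frac{(m+sx)^2}{x^2-1}\Big)|S|^2\,dx .$$
The real part is positive, since $A>0$ on $\mathcal O$. Thus $\operatorname{Re}Y(x_2)>0$, and $|Y+q|\ge c/h$ at $x_2$.

The segment $[x_2,x_1]$ is good. By Lemma 3.4, $S$ has type $q$ at $x_1$. It then has type $q$ along the contour and along its reflection in the real axis. The same argument applies from $x=-1$.

The four arcs form a closed curve, homotopic to the ellipse, on which $S$ has type $q$. By Lemma 3.2,
$$\mathcal L-\tfrac12+O(e^{-c/h})=\frac1{2\pi i}\oint\frac{S'}{S}\,dx .$$
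The right side is $\max(|m|,|s|)$ plus the number of enclosed zeros of $g$, which is an integer. ∎

**Proposition 4.2.** *Let $\eta>0$ be small and $\ell$ a large integer. Put $h=(\ell+\frac12)^{-1}$ and $\mu=hm$, and assume $|\mu|\le1+\eta$ and $|h\omega-\Omega_0(\mu)|\le\eta$. Then the disc*
$$|A-h^{-2}\mathcal A(h\omega,\mu)|\le\eta/h$$
*contains no angular eigenvalue if $|m|>\ell$, and exactly one if $|m|\le\ell$. This eigenvalue $A_{\ell m}(\omega)$ is simple and holomorphic in $\omega$, and*
$$A_{\ell m}(\omega)=h^{-2}\mathcal A(h\omega,\mu)+O(1).$$

*Proof.* Let $h\omega$ range over the whole $\eta$-neighbourhood of $[0,\Omega_0(\mu)]$. By Proposition 2.2 and compactness, Proposition 4.1 applies uniformly for $A$ in the disc.

Since $\partial_AL\ne0$, the quantity $|L(p)-\ell-\frac12|$ is comparable to $h|A-h^{-2}\mathcal A|$. It is less than $\frac12-c$ if $\eta$ is small. By Proposition 4.1 and (3.2), any eigenvalue in the disc is therefore at distance $O(1)$ from its centre.

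In particular, no eigenvalue lies on the boundary. The rank of the Riesz projection of the disc is thus independent of $\omega$. At $\omega=0$ the centre is $(\ell+\frac12)^2$, so the rank is $1$ if $|m|\le\ell$ and $0$ otherwise. ∎

### 4.2 The radial boundary conditions

We first convert the two boundary conditions into the hypothesis of Lemma 3.4.

**Lemma 4.3.** *Let $p_0\in\mathcal P$. For $p$ near $p_0$ with $|\arg\omega|$ small, one has $|Y+q|\ge c/h$ in each of the following situations.*

1. *$K(r_+)\neq0$ at $p_0$, $u$ is ingoing, and $q=-i\operatorname{sgn}(K(r_+))\sqrt V$. The estimate holds on a neighbourhood of any fixed $r_\sharp>r_+$ close enough to $r_+$.*
2. *$\omega>0$ at $p_0$, $u$ is outgoing, and $q=i\sqrt V$. The estimate holds on a neighbourhood of any fixed large $r_\sharp$.*
3. *$\omega=0$ at $p_0$, $u$ is outgoing, and $q=-\sqrt{-V}$. The estimate holds at any fixed large $r_\sharp$.*

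*Here the square roots are positive at $r_\sharp$ for the parameter $p_0$.*

*Proof.* (1) Let $y=(r_+-r_-)^{-1}\log\frac{r-r_+}{r-r_-}$, so that $\partial_y=\Delta\partial_r$. Suppose $K(r_+)>0$ at $p_0$. Follow the half-line $y=y_\sharp-\tau e^{i\pi/4}$, $\tau\ge0$, from a point close to $r_\sharp$. Along it $r$ stays close to $r_+$, so $-Q$ has a small argument, and the ingoing solution decays exponentially. The derivative
$$\frac{d}{d\tau}(u_y\bar u)=-e^{i\pi/4}Q|u|^2-e^{-i\pi/4}|u_y|^2$$
has positive imaginary part. So $\operatorname{Im}Y<0$ at the starting point, while $-q$ is close to the positive imaginary direction. If $K(r_+)<0$, use the conjugate half-line.

(2) The function $v=\sqrt\Delta\,u$ solves $v''=Gv$, with $G=(Q-M^2+a^2)/\Delta^2$. On a half-line of direction $e^{i\pi/4}$ starting near a large $r_\sharp$, the ratio $-G/\omega^2$ is close to $1$. Hence
$$\frac d{d\tau}(v'\bar v)=e^{i\pi/4}G|v|^2+e^{-i\pi/4}|v'|^2$$
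has negative imaginary part, and $\operatorname{Im}(v'/v)>0$ at the starting point. Since $Y=\Delta v'/v-\Delta'/2$, the estimate follows.

(3) Here $\lambda>0$ at $p_0$, and $m^2=O(|\lambda|)$. On $r=r_\sharp+\tau e^{i\pi/4}$,
$$Q/\Delta=\lambda-\omega^2r^2+O(r_\sharp^{-1}+h)\big(|\lambda|+|\omega r|^2\big).$$
If $|r|\ge10r_\sharp$, then $\arg r$ is within $0.1$ of $\pi/4$. If $|r|\le10r_\sharp$, then $|\omega r|^2$ is small compared with $|\lambda|$, because $h\omega$ is close to $0$. In both cases $\operatorname{Re}(e^{i\pi/4}Q/\Delta)>0$.

Also $0\le\arg\Delta<\pi/2$. Hence
$$\frac d{d\tau}(\Delta u'\bar u)=e^{i\pi/4}\frac Q\Delta|u|^2+e^{-i\pi/4}\Delta|u'|^2$$
has positive real part, and $\operatorname{Re}Y(r_\sharp)<0$. ∎

### 4.3 The elliptic critical point

Let $p$ be near $p_0\in\mathcal T$. The two exponents at $r_+$ then do not differ by an integer. By the standard theory of singular points [Olv, Chapters 5 and 7], the ingoing and outgoing solutions $u_{\rm in},u_{\rm out}$ are unique up to a factor. They can be chosen holomorphic in $(\omega,A)$. We write $[u,v]=\Delta(uv'-u'v)$, which is constant for two solutions.

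**Proposition 4.4.** *For $p$ near $p_0\in\mathcal T$, there is a function $\mathcal J=\mathcal I+O(e^{-c/h})$, holomorphic in $(\omega,A)$, such that*
$$[u_{\rm out},u_{\rm in}]=0\iff\mathcal J\in\{\tfrac12,\tfrac32,\tfrac52,\dots\}.$$
*Where $\operatorname{Re}\mathcal J>0$, the Wronskian is $e^{2\pi i(\mathcal J-1/2)}-1$ times a non-vanishing holomorphic function.*

*Proof.* Let $q=i\sqrt V$. In the coordinate (2.4) of $p_0$, consider the small square with vertices $\zeta_j=i^j\rho$, $j=0,\dots,3$. Along each side, $\operatorname{Re}\zeta^2$ is a non-constant affine function. By (2.4), the sides are good for $q$ when they run from $\zeta_0$ or $\zeta_2$ towards $\zeta_1$ or $\zeta_3$. They are good for $-q$ in the opposite direction.

By Lemmas 4.3, A.2 and 3.4, $u_{\rm out}$ has type $q$ at $\zeta_0$, and hence on the two sides issuing from $\zeta_0$. Likewise $u_{\rm in}$ has type $q$ on the two sides issuing from $\zeta_2$.

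For $j=1,3$, let $v_j$ be the solution with $v_j=1$ and $Y=Y_-$ at $\zeta_j$. It has type $-q$ on the two sides issuing from $\zeta_j$. Computing the Wronskians at $\zeta_j$, we see that $[u_{\rm out},v_j]$ and $[u_{\rm in},v_j]$ are non-zero, and that
$$\frac{[u_{\rm out},v_j]}{[u_{\rm in},v_j]}=\frac{u_{\rm out}(\zeta_j)}{u_{\rm in}(\zeta_j)}\big(1+O(e^{-c/h})\big).$$
Integrating the logarithmic derivatives along the four sides and using Lemma 3.2, we obtain
$$X:=\frac{[u_{\rm out},v_1]\,[u_{\rm in},v_3]}{[u_{\rm out},v_3]\,[u_{\rm in},v_1]}=e^{2\pi i(\mathcal I-1/2)}\big(1+O(e^{-c/h})\big).$$
We define $\mathcal J=\mathcal I+O(e^{-c/h})$ by $X=e^{2\pi i(\mathcal J-1/2)}$. Plücker's identity reads
$$X-1=\frac{[u_{\rm out},u_{\rm in}]\,[v_1,v_3]}{[u_{\rm out},v_3]\,[u_{\rm in},v_1]}. \tag{4.2}$$

It remains to separate the two factors of the numerator. If $[u_{\rm out},u_{\rm in}]=0$, then $u_{\rm out}$ has type $q$ on the whole square. Its number of zeros inside the square is then $I-\frac12+O(h)$, so $\operatorname{Re}\mathcal J\ge\frac12-O(h)$.

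If $[v_1,v_3]=0$, then $v_1$ has type $-q$ on the whole square. Its number of zeros inside is $-I-\frac12+O(h)$, so $\operatorname{Re}\mathcal J\le-\frac12+O(h)$. Both assertions now follow from (4.2). ∎

## 5 Global study

### 5.1 Non-trapped parameters

**Proposition 5.1.** *Let $p_0\in\mathcal P\setminus\mathcal T$. For $p$ near $p_0$ with $|\arg\omega|$ small, no non-zero radial solution is both ingoing and outgoing.*

*Proof.* Suppose that $u$ is such a solution. We apply Lemmas 4.3 and 3.4 along the contours of Lemma A.2, in each case of Lemma 2.1.

In case (a), fix $r_*>r_+$. Coming from infinity, $u$ has type $i\sqrt V$ at $r_*$. Coming from the horizon, it has type $-i\sqrt V$. This is impossible.

In cases (b) and (c), $u$ has type $-\sqrt{-V}$ at every fixed point of $(r_1,r_2)$. Indeed, the real axis run leftwards is good for this branch. We enter the interval by Lemma A.2(ii) if $r_2<\infty$, and by Lemma 4.3(3) if $r_2=\infty$.

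In case (b), coming from the horizon gives type $+\sqrt{-V}$ at a point just to the right of $r_1$. This is again a contradiction.

In case (c), put $\xi=\int_{r_+}^r\sqrt{-V}\,dr/\Delta$ at the parameter $p_0$. Since $V$ has a simple zero at $r_+$, the function $\xi^2$ is a local coordinate there. For small $\delta>0$, the broken line through $\xi=\delta,\ i\delta,\ -\delta$ is good for $-\sqrt{-V}$. In the variable $r$ it is a closed loop around $r_+$, along which the square root changes sign. After this loop, $u$ therefore has type $+\sqrt{-V}$. But the ingoing condition makes $Y$ meromorphic, hence single-valued, near $r_+$. This is a contradiction. ∎

**Corollary 5.2.** *Consider a sequence of quasinormal modes with $|\omega|\to\infty$ and $\arg\omega\to0$. Then $|p|^{-1}\cdot p$ is bounded, and all its limit points lie in $\mathcal T$.*

*Proof.* Normalise the angular eigenfunction $S$ in $L^2$ and put $\sigma=\int x^2|S|^2$. By (4.1),
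$$E:=\int(1-x^2)|S'|^2+\Big(\frac{(m+sx)^2}{1-x^2}+s^2\Big)|S|^2\,dx=A+b^2\sigma+O(|b|).$$
We have $E\ge0$. The Cauchy–Schwarz inequality gives $(1-\sigma)E\ge\max(|m|-|s|,0)^2$. So $|p|^{-1}\cdot p$ is bounded, and its limit points are real and satisfy (2.1). They lie in $\mathcal T$ by Proposition 5.1. ∎

### 5.2 Description of the spectrum

*Proof of Theorem 1.2.* Since $\{p(\mu):|\mu|\le1\}$ is compact, Proposition 4.4 holds uniformly near it. Choose $\eta$ small enough that Propositions 4.2 and 4.4 apply, and that $J(\cdot,\mu)$ is injective near the closed disc of centre $\Omega_0(\mu)$ and radius $\eta$. Then choose $\nu_0$ so small that $|J|\ge2\nu_0$ on the boundary of this disc, and that $\partial_\nu\arg\Omega<0$ on $[-1,1]\times[0,\nu_0]$.

**Existence.** Fix $\ell$ large and $|m|\le\ell$, and put $h=(\ell+\frac12)^{-1}$ and $\mu=hm$. Propositions 4.2 and 4.4 give, for $|h\omega-\Omega_0(\mu)|\le\eta$,
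$$h\,\mathcal J\big(\omega,m,A_{\ell m}(\omega)\big)=J(h\omega,\mu)+O(h^2).$$
Let $0\le n\le\nu_0\ell$. By Rouché's theorem, the equation $\mathcal J=n+\frac12$ has exactly one solution $\omega_{\ell mn}$ in this disc. It is a simple root, and it satisfies (1.2).

By Propositions 4.2 and 4.4, it defines a simple quasinormal mode. Propositions 4.1 and 4.4 give (1.3). Since (1.3) determines $\ell$ and $n$ from $p$, these modes are distinct.

**Completeness.** Take a mode with $|\omega|\ge C$ and $|\arg\omega|\le\theta_0$. By Corollary 5.2, a rescaling of $p$ is as close as we like to some $p(\mu)$, provided $C$ is large and $\theta_0$ is small.

Proposition 4.1 gives a large integer $\ell$ with $L(p)=\ell+\frac12+O(\ell^{-1})$. With $h=(\ell+\frac12)^{-1}$, it follows that $A=h^{-2}\mathcal A(h\omega,hm)+O(1)$. By Proposition 4.2, $|m|\le\ell$ and $A=A_{\ell m}(\omega)$.

By Proposition 4.4, $\mathcal J=n+\frac12$ with $n\ge0$. Since $I$ vanishes on $\mathcal T$, we have $n\le\nu_0\ell$. Hence $p=p_{\ell mn}$.

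**Counting.** Decrease $\theta_0$ so that $\arg\Omega(\mu,\nu_0)<-2\theta_0$ for all $\mu\in[-1,1]$. Consider the set
$$\mathcal D=\big\{\varrho\,(1,\mu,\nu):\ |\mu|\le1,\ \ 0\le\nu\le\nu_0,\ \ \arg\Omega(\mu,\nu)\ge-\theta,\ \ 0\le\varrho\le|\Omega(\mu,\nu)|^{-1}\big\}.$$
It is bounded, and its boundary is a finite union of Lipschitz surfaces, because $\partial_\nu\arg\Omega<0$.

By the first two parts and (1.2), the modes to be counted correspond to the points $(\ell+\frac12,m,n+\frac12)$ of $R\mathcal D$. The only exceptions are points at bounded distance from the boundary, and there are $O(R^2)$ of these. The number of modes is therefore $\operatorname{vol}(\mathcal D)R^3+O(R^2)$.

The volume element is $\varrho^2\,d\varrho\,d\mu\,d\nu$, so $\operatorname{vol}(\mathcal D)=w(\theta)$. Finally, the condition on $\arg\Omega$ reads $\nu\le\theta\,\Omega_0/\Gamma+O(\theta^2)$, which gives the expansion of $w$. ∎

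## A Contour deformations

In this appendix the parameter is real and fixed.

**Lemma A.1.** *Let $p\in\mathcal O$, and put $y_*=\sqrt B/|b|\in(0,\infty]$. There is a contour, good for $\sqrt W$, which joins a point of $(1,\infty)$ to a point $iy$ with $0<y<y_*$ through the open first quadrant.*

*Proof.* The function $W$ has no zero in the open quadrant. Let $\xi$ be the primitive of $\sqrt W/(x^2-1)$ there with $\xi(0)=0$, and put $F=\operatorname{Re}\xi$. Then $F$ is harmonic and has no critical point. It extends continuously to the boundary, with $F(1)=-\infty$ if $m\ne0$.

The argument of the integrand on the two axes shows that:

- $F=0$ on $[0,x_+]$ and $F\le0$ on $[x_+,1]$;
- $F$ increases strictly to $+\infty$ on $(1,\infty)$;
- $F(iy)$ increases strictly from $0$ to some $F_*\in(0,\infty]$ for $0<y<y_*$, and equals $F_*$ for $y\ge y_*$.

At infinity, $F=|b|\operatorname{Re}x+F_*+o(1)$ if $b\neq0$, and $F\to\infty$ if $b=0$.

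Fix $\alpha\in(0,F_*)$. The level set $\{F=\alpha\}$ is a compact curve. It meets the boundary transversally at exactly two points, one on $(1,\infty)$ and one on $(0,iy_*)$. So it contains an arc joining them.

The map $\xi$ sends this arc onto a vertical segment, and has a holomorphic inverse near that segment. The two axes correspond to the horizontal lines through its ends. We tilt the segment slightly, keeping its ends on these lines, so that $\operatorname{Re}\xi$ increases along it. Its preimage is the required contour. ∎

**Lemma A.2.** *Let $r_+<r_*<r_\sharp$, with $V>0$ on $(r_*,r_\sharp]$, and let $q=i\sqrt V$ there. There is a contour, good for $q$, which starts as close as we like to $r_\sharp$ and ends:*

- *(i) at $r_*$, if $V(r_*)>0$;*
- *(ii) at a real point just beyond $r_*$, where $q$ has become $-\sqrt{-V}$, if $r_*$ is a simple zero of $V$;*
- *(iii) at $\zeta=\rho$, for any small enough $\rho>0$, if $r_*$ is a double zero.*

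*The same holds if $r_+<r_\sharp<r_*$, $V>0$ on $[r_\sharp,r_*)$ and $q=-i\sqrt V$. The final branch in (ii) is then $+\sqrt{-V}$, and the endpoint in (iii) is $\zeta=-\rho$. In this position, the conclusion of (ii) also holds for $q=+i\sqrt V$.*

*Proof.* Let $\xi=\int_{r_*}^r\sqrt V\,dr/\Delta$. A contour is good for $q$ when $\operatorname{Im}\xi$ has negative derivative along it.

Near $r_*$, in a real local coordinate $t$, the function $\xi$ equals $t$, $t^{3/2}$ or $t^2/2$ in the three cases respectively. So for small $\delta$, it has a holomorphic inverse on the rectangle $0\le\operatorname{Re}\xi\le\xi(r_\sharp)$, $0<\operatorname{Im}\xi\le\delta$.

In case (i), follow the segment from $\xi(r_\sharp)+i\delta$ to $0$. In the other two cases, follow the segment from $\xi(r_\sharp)+i\delta$ to $i\delta'$, with $0<\delta'<\delta$.

In case (iii), the endpoint is $\zeta=\sqrt{2\delta'}$. In case (ii), continue by segments to $-\delta'$ and then to $-i\delta'$. The argument of $\xi$ reaches $3\pi/2$, so that $t<0$, and $\sqrt V$ has become $i\sqrt{-V}$.

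For $r_\sharp<r_*$, repeat the construction with $\xi=\int_r^{r_*}\sqrt V\,dr/\Delta$. The last assertion follows by complex conjugation. ∎
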